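\documentclass[11pt]{amsart}
\usepackage{mathpazo,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{defn}[prop]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\La}{\Lambda}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sig}{sig}

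\title{S-duality for irreducible divisor classes on Calabi-Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the S-duality conjecture for irreducible ample divisor classes on every Calabi-Yau threefold $X$. If an ample linear system consists of integral surfaces and has a smooth member, then the Donaldson-Thomas invariants counting 2-dimensional sheaves on its members are the coefficients of a vector-valued modular form of weight $-1-b_2(X)/2$. The other members may have any singularities, isolated or not. The proof attaches a very ample surface to each of them, smooths the union, and recovers the original invariants from the result.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth complex projective 3-fold with $K_X\cong\O_X$ and $H^1(\O_X)=0$. Let $L$ be an ample line bundle such that
\begin{equation}\label{hyp}
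\text{\emph{every member of $|L|$ is integral, and some member $S$ is smooth.}}
\end{equation}
Integrality is automatic when $L$ generates $H^2(X,\Z)$ modulo torsion.

Give $\La_X=H^2(X,\Z)/\text{torsion}$ the form $x\cdot y=\int_XLxy$, and identify its dual with $H^4(X,\Z)/\text{torsion}$. A rank 1 torsion-free sheaf $F$ on a member of $|L|$ is a stable sheaf on $X$. Let $DT(\mu,m)$ be the invariant of \cite{Th} counting those with $\ch_2(F)+L^2/2=\mu\in\La_X^*$ and $\chi(F)=m$. The series
$$
h_\mu(\tau)=\sum_{m\in\Z}DT(\mu,m)\,q^{\,\chi(\O_S)-m+\frac12\mu\cdot(\mu-L)-\frac1{24}e(S)},\qquad q=e^{2\pi i\tau},
$$
depends only on $\mu$ modulo $\La_X$.

\begin{theorem}\label{main}
Assume \eqref{hyp}. Then the $h_\mu$ converge on the upper half plane, and
$$
h_\mu(-1/\tau)=\frac{(-1)^{\dim|L|}}{\sqrt{|\La_X^*/\La_X|}}\,(-i\tau)^{-1-b_2(X)/2}\sum_{\nu\in\La_X^*/\La_X}e^{-2\pi i\,\mu\cdot\nu}\,h_\nu(\tau).
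$$
Thus $(h_\mu)$ is a weakly holomorphic vector-valued modular form of weight $-1-b_2(X)/2$.
\end{theorem}

This was predicted by string theorists \cite{MSW,GSY,dB,DM}. Gholampour, Sheshmani and Thomas \cite[Section 4]{GST} stated it as a conjecture about sheaves when $\operatorname{Pic}X=\Z L$, and Theorem \ref{main} proves the case $k=1$ of their statement for every $X$. For reducible classes one expects only mock modularity \cite{AP}, and we do not treat them.

The closest earlier result is Sheshmani's recent proof for the hyperplane class of the quintic \cite{Sh}. It is a local analysis of the singularities $A_1,\dots,A_4,D_4$ which occur on hyperplane sections of a general quintic. The analogue for fibres of K3 fibrations is studied in \cite{GS}, following \cite{MP}. Maulik suggested \cite{FT1} that in general modularity should come from the theory of Kudla and Millson \cite{KM,Ga}, applied to Noether-Lefschetz loci in $|L|$. Two difficulties stand in the way.
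\begin{itemize}
\item The period map does not extend over singular surfaces, and we have no control over the singularities which occur in $|L|$.
\item A family of singular surfaces can have dimension equal to the geometric genus of their resolutions. Sheaves on these surfaces then need not be limits of sheaves on smooth ones, and they contribute to $h_\mu$ in their own right.
\end{itemize}

To deal with the first we make modularity a local property on $|L|$. We twist sheaves on a surface $S$ by arbitrary classes in $H^2(\O_S)$. The virtual class becomes a cycle $\cZ$ in the bundle of these classes, periodic under $H^2(S,\Z)$. Such a cycle has a class in the cohomology of a theta line bundle on $H^2(S,\Z)\otimes E_q$, where $E_q$ is the Tate curve. We call it modular if it extends over the moduli stack of elliptic curves (Definition \ref{defmod}).

\begin{theorem}\label{local}
Assume \eqref{hyp}. Let $k$ be odd and suppose that $|kL|$ has a smooth member. Let $S\in|kL|$ be an integral surface carrying a class $\lambda\in H^2(S,\Z)$ with $\lambda\cdot L$ prime to $k$. Then $\cZ$ is modular near $S$.
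\end{theorem}

Theorem \ref{main} follows by integrating the case $k=1$ over $|L|$. The larger $k$ are there to deal with the second difficulty. We add to $S$ a surface $A$ of high degree. Among the integral surfaces near $S+A$ the troublesome families are less singular than $S$, so we may assume Theorem \ref{local} for them. We then recover the cycle of $S$ from theirs by a residue along the locus of reducible surfaces. The residue is modular, and can be computed, because of the identity
\begin{equation}\label{odd}
\sum_{n\in\Z}(-1)^nq^{n(n-1)/2}=0.
\end{equation}
Adding a free component imitates the combs used to deform curves \cite{Ko}, and the dimension estimates imitate Ng\^o's \cite{Ngo}. The theta line bundles are Looijenga's; they are attached to 4-manifolds in \cite{GKMP}.

\begin{example}
Theorem \ref{main} applies in the following cases.
\begin{itemize}
\item For eleven of the thirteen hypergeometric families, the polar parts of the $h_\mu$ are computed in \cite{AFKPS}. For the double cover of the quintic del Pezzo 3-fold they are computed in \cite{AFKPS2}. The modularity which is tested in these papers holds to all orders.
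\item The Reye congruence is the quotient of a 3-fold in $\P^4\times\P^4$ by the involution exchanging the factors. The images of the divisors of type $(1,0)$ are non-normal surfaces in the primitive class. They move in 4 dimensions and their resolutions have $p_g=4$. So the second difficulty occurs here even for general $X$.\hfill$\oslash$
\end{itemize}
\end{example}

\subsection*{Tools}
We work with complex analytic spaces and use three standard constructions without repeating them. They are Kuranishi spaces of coherent sheaves with their virtual classes \cite{ST,BF,Pa}, the splitting of virtual classes on expanded degenerations \cite{LW,MPT}, and the computation of virtual degrees by multivalued perturbations \cite{FO}. We apply them to sheaves twisted by an explicit cocycle, whereas the references treat untwisted objects. The twist is locally trivial and does not affect $R\mathcal Hom(F,F)$, so the constructions are the same. The inputs which are not formal, namely properness and the vanishing of higher obstructions, are proved below.

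\section{Twisted sheaves and theta functions}

\subsection{Periodic cycles}
A lattice is a free abelian group $\La$ of finite rank with an integral symmetric form, possibly degenerate. We write $b^\pm$ for its indices and $\sig=b^+-b^-$. Cohomology groups used as lattices are taken modulo torsion. Put $\K=\CC(\!(q)\!)$ and $P=\prod_{n\ge1}(1-q^n)$.

Let $\mathcal E\to\mathcal M$ be the universal elliptic curve over $\CC$, with Hodge bundle $\omega$. Let $\cL_\La$ be the symmetric line bundle on $\La\otimes\mathcal E$, rigidified along zero, whose pullback by each $\lambda\in\La$ is fibrewise $\O(-\lambda^2[0])$. Let
$$
D(\La)=(R\pi_*\cL_\La)^\vee,
$$
a complex on $\mathcal M$. It is covariant for maps preserving the form, and takes orthogonal sums to tensor products. By the index theorem \cite[Section 16]{Mu} its cohomology sheaves are locally free and vanish in degrees $>-b^+$. If $\La$ is unimodular, it is a line bundle placed in degree $-b^+$.

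Over the Tate curve it can be described as follows. Introduce a symbol $y^\chi$ for each function $\chi\colon\La\to\Z$ with
$$
\chi(\lambda+\mu)-\chi(\lambda)-\chi(\mu)+\chi(0)=\lambda\cdot\mu,
$$
and set $y^{\chi-1}=q\,y^\chi$. Let $\lambda$ act by $y^\chi\mapsto(-1)^{\lambda^2}y^{\chi(\,\cdot\,+\lambda)}$. These are the monomial sections of the pullback of $\cL_\La$ to the rigid analytic torus $\La\otimes\mathbb G_m$. Let $O(\La)$ be the space of all sections and $O(\La)'$ its continuous dual. The torus is Stein and its quotient by $\La$ is $\La\otimes E_q$, so GAGA gives
\begin{equation}\label{tate}
D(\La)\otimes\K\;\simeq\;O(\La)'\otimes^{\mathbf L}_{\K[\La]}\K.
\end{equation}

Now let $\La$ be a constructible sheaf of lattices on a manifold $B$. Then $D(\La)$ is a constructible complex on $B$. For a quasi-coherent sheaf $\cN$ on $\mathcal M$, put
$$
\sH^r(B,\La;\cN)=\Ext^r\big(D(\La),\cN_B\big).
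$$
The Tate curve makes $\K$ such a sheaf, and $q$-expansion embeds each $\omega^w$ in it.

\begin{defn}\label{defmod}
A class $c\in\sH^r(B,\La;\K)$ is \emph{modular} if $P^sc$ comes from $\sH^r(B,\La;\omega^w)$ for some integers $s,w$. Equivalently, $P^sc$ vanishes with coefficients in $\K/\omega^w$.\hfill$\oslash$
\end{defn}

\begin{lemma}\label{support}
Let $B$ be a complex $n$-fold, stratified by connected complex submanifolds $\Sigma$ along which $\La$ is locally constant with $b^+\ge2\dim\Sigma+1$.
\begin{enumerate}[(a)]
\item $\sH^r(B,\La;\cN)=0$ for $r\le2n$.
\item A class of degree $2n+1$ vanishes if it vanishes near one point of each stratum with $b^+=2\dim\Sigma+1$.
\item Pullback along a surjection $\La'\to\La$ preserving the form is injective in degree $2n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K=R\mathcal Hom(D(\La),\cN_B)$. Then
$$
i_\Sigma^!\mathcal K=R\mathcal Hom\big(D(\La)|_\Sigma,\cN_\Sigma\big)[-2\codim\Sigma]
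$$
has locally constant cohomology in degrees $\ge b^++2\codim\Sigma\ge2n+1$. Removing strata one at a time gives (a) and (b). In (c) the kernel lies in the radical. By K\"unneth, the fibre of $D(\La')\to D(\La)$ therefore lies in degrees $\le-b^+-1$, and the proof of (a) applies to it.
\end{proof}

Let $W\to B$ be an oriented real vector bundle, with a homomorphism from $\La$ to its sheaf of sections. A \emph{periodic cycle} of codimension $r$ consists of a formal sum $\cZ=\sum Z_\chi y^\chi$ over each small open set $U$, where $\chi$ is a function on $\La(U)$ as above and $Z_\chi$ is a cycle of codimension $r$ in $W|_U$. We require that the sums be compatible with restriction, that they be invariant when $\La$ acts on both $W$ and the $y^\chi$, and that the part with $\chi(0)\ge m$ be locally finite for each $m$.

By invariance, the part with $\chi(\lambda)\ge m$ is also locally finite for each $\lambda$. So pairing with $\cZ$ converges $q$-adically and maps $O(\La)'$ equivariantly to closed $\K$-valued currents on $W$. The fibres of $W$ are contractible, so by \eqref{tate} we get
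$$
[\cZ]\in\sH^r(B,\La;\K).
$$
Like any cycle class, this commutes with products, proper intersections and proper pushforward, and is invariant under deformation and under translation by a section of $W$. It also commutes with $q$-adically convergent sums.

Suppose that $\Gamma$ is a constant subgroup of the radical of $\La$, and that every $\chi$ which occurs is $\Gamma$-invariant. We can \emph{sweep} $\cZ$ along $\Gamma$, by translating it over a fundamental parallelepiped. This gives a periodic cycle of codimension $r-\rk\Gamma$. Its class is the contraction of $[\cZ]$ with the generator of $H_{\rk\Gamma}(\Gamma,\Z)$. Under \eqref{tate} this is the canonical generator of the lowest cohomology sheaf $\omega^{\rk\Gamma}$ of $D(\Gamma)$. So sweeping preserves modularity.

The basic example lives over a point. Let $\La$ be unimodular with characteristic vector $c$, and let $\gamma\mapsto\gamma^+\in W$ be the quotient of $\La_\R$ by a maximal negative definite subspace. Put
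$$
\chi_0(\lambda)=\frac{(2\lambda-c)^2-\sig\La}8,\qquad
\Theta_\La=\sum_{\gamma\in\La}(-1)^{\gamma^2}[\gamma^+]\,y^{\chi_0(\,\cdot\,+\gamma)}.
$$

\begin{lemma}\label{theta}
$P^{3\sig\La}[\Theta_\La]$ comes from an isomorphism $D(\La)\simeq\omega^{2b^+-b^-}[b^+]$.
\end{lemma}

\begin{proof}
Up to sign the class is independent of $c$, and also of $W$ since the choices form a connected space. It is multiplicative. As $\La\oplus\langle1\rangle\oplus\langle-1\rangle$ is diagonalizable, we may assume that $\La$ has rank 1. For $\langle-1\rangle$ the class is $\sum(-1)^nq^{n(n-1)/2}y^n$. By the triple product formula this is $P^3$ times the canonical section of $\O([0])$, up to sign. For $\langle1\rangle$ it is the cocycle taking a generator to a single monomial. Its Serre pairing with that canonical section is $\pm P^{-3}$.
\end{proof}

\subsection{Twisted sheaves}
Over $|kL|$ we have the sheaf of lattices $\La$ with stalks $H^2(S,\Z)$, and the vector bundle $V$ with fibres $H^2(\O_S)$, of rank $N=\dim|kL|$. We let $\lambda\in\La$ translate $V\oplus\R$ by $(\lambda^{0,2},\lambda\cdot L)$.

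Choose three very ample divisors with no common point on $S$. Their complements cover all nearby surfaces. A class $b\in H^2(\O_S)$ is represented by a function $\beta$ on the intersection of the three complements in $X$. A \emph{$b$-twisted sheaf} consists of three analytic coherent sheaves, with gluing maps whose triple product is $e^\beta$. Locally on $|kL|$ we let $\beta$ range over an $N$-dimensional space mapping isomorphically to each fibre of $V$.\footnote{The representatives of $b$ form an affine space, so the choice does not affect virtual classes.}

Over the locus of integral surfaces, let $M$ be the space of triples $(S,b,F)$ with $F$ a $b$-twisted rank 1 torsion-free sheaf on $S$. These sheaves are simple, so their Kuranishi spaces glue. As in \cite{Th}, $\tau^{[1,2]}R\Hom_X(F,F)$ gives a perfect obstruction theory relative to the space of $\beta$. So $M$ has virtual dimension $N$.

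The cocycle $\beta$ is a smooth coboundary, uniquely up to homotopy. Hence $F$ has a class in topological K-theory, and we can put
$$
\chi_F(\lambda)=\chi(F\otimes\lambda),\qquad\deg F=\chi_F(L)-\chi_F(0).
$$
Each section $\lambda$ of $\La$ is the Chern class of a $\lambda^{0,2}$-twisted line bundle, and so acts on $M$.

The twist need not be torsion, so boundedness requires an argument.

\begin{lemma}\label{bounded}
Take a flat family of surfaces in a smooth projective 3-fold, with a family of cocycles $\beta$. Work near a member which is integral, or which is the surface $S+A$ of Section \ref{sec3}. Then the twisted rank 1 torsion-free sheaves on integral members, of bounded degree and with $\chi(F)\ge m$, are among the fibres of one twisted coherent sheaf parameterized by a space proper over the base.
\end{lemma}

\begin{proof}
Take a general pencil of high degree and blow up its base points. Our surfaces become families of reduced, connected, locally planar curves over $\P^1$, with a section. On an integral member all the curves are integral. (Near $S+A$ we use the notation of Section \ref{add}: a reducible curve would force the limit of $\phi$ to have more than $2g-2$ zeros on $C$.)

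Let $J$ be the relative compactified Jacobian for a general polarization. It is projective, it has a universal sheaf, and a determinant of cohomology $\theta$ is relatively ample \cite{Si}. The twist is trivial over each of two discs covering $\P^1$. On the annulus between them it is the exponential of a section of $R^1\O$. Reglue $J$ by the corresponding translation to get $J^b$. The reflexive hull $F^{**}$ has torsion-free fibres, so it defines a holomorphic section of $J^b$.

A partition of unity gives a smooth identification of $J^b$ with $J$ which is holomorphic on fibres. Transport a fibrewise positive form in $c_1(\theta)$ and add a large multiple of an area form on $\P^1$. We get a closed form which is positive on complex lines, locally uniformly on the base. By Riemann-Roch its integral over our section is a negative multiple of $\chi(F^{**})$ plus a bounded term. So $\chi(F^{**})$ is bounded above, and the sections have bounded volume.

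By Bishop's theorem they lie in finitely many components of the Barlet space, each proper over the base \cite{Li}. The universal sheaf on $J$ gives a twisted coherent sheaf over each component. Finally $F^{**}/F$ has bounded length, and such quotients form a proper Douady space.
\end{proof}

Given Lemma \ref{bounded}, separatedness and properness can be checked on meromorphic families over a punctured disc, as in algebraic geometry. To see this, first fix $(S,b)$. The sheaves embed in direct images of twisted line bundles on a resolution, with quotients of dimension $\le1$. So the fibres of $M$ are algebraic spaces of finite type, and the valuative criterion makes them compact. Next let $T^\circ\to M$ come from the lemma, with $T^\circ$ Zariski open in a normal space $T$, and let $t\in T$. Isomorphism is a constructible condition, so the closure of the graph in $T\times M$ is analytic. Near the compact fibre it is proper over a neighbourhood of $t$. Its image contains a general arc through $t$, so it is the whole neighbourhood.

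For integral surfaces the unique limit along an arc is the reflexive extension. So $\{\chi(F)\ge m\}\subset M$ is proper over $V\oplus\R$, under the map $(b,\deg F)$.

\subsection{Severi strata}
Stratify the locus of integral surfaces so that over each stratum the family is topologically locally trivial and has a simultaneous resolution $\nu\colon\wt S\to S$. The adjoint ideal $\mathfrak a\subset\O_X$ of $S$ is defined by $\nu_*\omega_{\wt S}=\mathfrak a\,\omega_S$ and $I_S\subset\mathfrak a$.

\begin{lemma}\label{severi}
Let $S$ lie in a stratum $\Sigma$.
\begin{enumerate}[(a)]
\item $T_S\Sigma\subset H^0(\omega_S)$ consists of forms which lie locally in the image of $\nu^*\Omega^2_X\to\omega_{\wt S}$. In particular $\dim\Sigma\le p_g(\wt S)$.
\item $b^+(H^2(S))\ge2p_g(\wt S)+1$.
\item The image of $M$ in $V$ has dimension $\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift a tangent vector of $\Sigma$ locally to the simultaneous resolution and contract it with the volume form of $X$. This gives the corresponding section of $\omega_S$, and proves (a). Transcendental classes on $\wt S$ vanish on the preimage of the singular locus, so they come from $S$. With $L$ they give (b). A $b$-twisted sheaf gives a twisted line bundle on $\wt S$. So the image of $b$ under the surjection $H^2(\O_S)\to H^2(\O_{\wt S})$ comes from an integral class. Over $\Sigma$ such $b$ form a set of dimension at most $\dim\Sigma+N-p_g(\wt S)\le N$.
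\end{proof}

We call $\Sigma$ a \emph{Severi stratum} if $\dim\Sigma=p_g(\wt S)$.

Let $k$ be odd, so that $\lambda^2\equiv\lambda\cdot L\pmod2$. By (c), the pushforward of the virtual class with weights $(-1)^{\deg F}y^{\chi_F}$ is a periodic cycle $\cZ$ of real codimension $2N+1$ in $V\oplus\R$. This is the cycle of Theorem \ref{local}.

Over smooth surfaces, $M$ is a union of relative Hilbert schemes of points lying over the graphs of the sections $\gamma^{0,2}$. The obstruction bundle is the relative cotangent bundle. By G\"ottsche's formula $\sum e(S^{[n]})q^n=P^{-e(S)}$ we have there
\begin{equation}\label{smooth}
\cZ=\pm\,|H^2(X,\Z)_{\mathrm{tors}}|\;P^{-e(S)}\,\Theta_\La.
\end{equation}
This is modular by Lemma \ref{theta}. No nonzero power of $P$ is a weakly holomorphic modular form, so \eqref{smooth} also fixes the integers $s,w$ of Definition \ref{defmod}. Lemmas \ref{support} and \ref{severi} now give the following.

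\begin{cor}\label{glue}
Suppose that $|kL|$ has a smooth member. Then $\cZ$ is modular on an open set of integral surfaces if it is modular near each point of that set which lies in a Severi stratum.
\end{cor}

\section{Proof of Theorem \ref{local}}\label{sec3}

Put $d(S)=-1$ if $S$ is smooth. Otherwise let $d(S)\ge0$ be the $L$-degree of the 1-cycle underlying $V(\mathfrak a)$. It is constant on strata, and is $\le0$ exactly when $S$ is normal. We use induction on $d(S)$, starting from \eqref{smooth}. Fix a singular $S=\{\sigma=0\}$ as in the theorem.

\subsection{Adding a component}\label{add}
Let $a\gg0$ be even and prime to $k$, and let $A=\{f=0\}\in|aL|$ be general. The curve $C=S\cap A$ is integral, of arithmetic genus $g$ given by $2g-2=ka(k+a)L^3$. Let $U$ be a product of small balls around $S\in|kL|$ and $A\in|aL|$. Choose $\Phi\subset H^0(L^{k+a})$ mapping isomorphically to $H^0(\omega_C)$. By the Koszul complex,
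$$
(\sigma,f,\phi)\longmapsto f\sigma+\phi
$$
identifies a neighbourhood $B$ of $U\times0$ in $U\times\Phi$ with an open set in $|(k+a)L|$. The surfaces in $B^\circ=B\setminus U$ are integral. We mark the objects belonging to $|(k+a)L|$ with a prime. Thus $N'=N+N_A+g$, where $N_A=\dim|aL|$, and on $U$ there is an exact sequence
$$
0\to H^1(\O_C)\to V'\to V\oplus V_A\to0.
$$

Let $\wt B\to B$ be the blow up of $U$, with exceptional divisor $E=U\times\P^{g-1}$. On $\wt B$ we write the equation as $f\sigma+\epsilon\phi$, with $\phi\ne0$ and $E=\{\epsilon=0\}$. Fix a smooth point $p\in C$. We shrink $B$ whenever it is convenient, and $O(1)$ means bounded independently of $a$.

\begin{prop}\label{drop}
Every Severi stratum $\Sigma'$ meeting $B^\circ$ has the following properties.
\begin{enumerate}[(a)]
\item $\codim\Sigma'\le d(S)\,a+O(1)$.
\item Its members in $B^\circ$ are smooth near $p$.
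\item Its members $S'$ have $d(S')<d(S)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $S+A$ is in the closure of $\Sigma'$. Take any arc in $\Sigma'$ tending to it. We claim that every $h\in H^0(\mathfrak a\otimes L^{k+a})$ is a limit of sections of the adjoint ideals along the arc.

Take a semistable model of the resolutions. Over the generic point of $C$ the total space has the form $xy=t^m$. So we may assume that resolutions of $S$ and $A$ are joined in the central fibre by a chain of surfaces ruled over $C$. The section $h$ defines 2-forms on $S$ and $A$ with logarithmic poles along $C$. Since $h\in\mathfrak a$ and $A$ is general, their common residue $\alpha$ is regular on the normalization of $C$, and on the resolutions they have no other poles. Put $\alpha\wedge d\log z$ on the ruled surfaces, with $z$ the fibre coordinate, and zero on all other components. This is a section of the dualizing sheaf of the central fibre. It extends, because $h^0(\omega)$ is constant in a semistable family \cite{St}. This proves the claim.

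Since $T\Sigma'=H^0(\omega_{\wt S'})$, we get $\codim\Sigma'\le h^0(L^{k+a}\otimes\O_X/\mathfrak a)$, which is (a). By Lemma \ref{severi}(a) the elements of $T_{S'}\Sigma'$ vanish at the singular points of $S'$. Some $h$ is nonzero at $p$, so curve selection gives (b).

For (c), first suppose that $d'=d(S')>0$. A subscheme whose 1-cycle has degree $\ge\delta$ imposes at least $\delta a-c(\delta)$ conditions on $H^0(L^{k+a})$, as one sees by cutting with a general very ample divisor. Applied to the adjoint ideal $\mathfrak a'$ with $\delta=d(S)+1$, this and (a) give $d'\le d(S)$. So a component of the singular curve of $S'$ moves in a Chow variety of dimension $O(1)$. Let $m$ be the multiplicity of $S'$ along it. At a general point of $\Sigma'$, the tangent vectors which fix this curve vanish along it to order $m$. But $\mathfrak a'$ contains the Jacobian ideal, which has order $m-1$. So these vectors vanish on a subscheme of degree $\ge d'+1$. Hence $\codim\Sigma'\ge(d'+1)a-O(1)$, and $d'<d(S)$.

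It remains to exclude $d'=d(S)=0$. In this case $V(\mathfrak a')$ is finite and imposes $O(1)$ conditions by (a). For $a\gg0$ the bundle $L^{k+a}$ separates all subschemes of bounded length, so $\mathfrak a'\otimes L^{k+a}$ is globally generated. Therefore every local section of $\mathcal K=\nu_*\omega_{\wt S'}$ lies in the image of $\nu^*\Omega^2_X$.

Let $\mathfrak m$ be the ideal of a singular point, and take a resolution on which $\mathfrak m\O=\O(-Z)$. Along a component of $Z$ of multiplicity $r$, forms from $X$ vanish to order $\ge2r-1\ge r$. So $\mathcal K=\nu_*\omega_{\wt S'}(-Z)$. Let $t\in\mathfrak m$ be general. If $\alpha\in\omega_{S'}$ and $t\alpha\in\mathcal K$, then $t\alpha$ vanishes on $Z$ and on the strict transform of $\{t=0\}$, so $\alpha\in\mathcal K$. Thus $t$ is injective on the finite length module $\omega_{S'}/\mathcal K$, which must be zero. But a generator of $\omega_{S'}$ is not in the image of $\nu^*\Omega_X^2$, since the Jacobian ideal lies in $\mathfrak m$.
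\end{proof}

\subsection{A class of square $-1$}
Every ample class on $X$ is effective, by Riemann-Roch and Miyaoka's inequality. So \eqref{hyp} makes $L$ primitive in $\La_X$, and hence in the even unimodular lattice $\La_A=H^2(A,\Z)$. Put
$$
\rho=(aL,-kL)\in\La\oplus\La_A,\qquad\rho^2=2g-2.
$$
By Mayer-Vietoris, $\La'|_U$ surjects onto $\rho^\perp$, with kernel rationally spanned by $H^1(C)$.

There is a class $u=(u_S,u_A)$, constant on $U$, with
$$
u\cdot\rho=1,\qquad u^2=0.
$$
Indeed, by hypothesis we can find $u_S\in H^2(S,\Z)$ of even degree with $a\,u_S\cdot L\equiv1\pmod k$. Then $u_S^2$ is even. We choose the degree of $u_A$ to make $u\cdot\rho=1$, and adjust its square using a hyperbolic plane in $L^\perp\subset\La_A$. So $\Pi=\langle\rho,u\rangle$ is a hyperbolic plane. Let $\La^\perp\subset\La'|_U$ be the preimage of $\Pi^\perp$.

By the Morse lemma, near $p$ our surfaces have equations $xx'+\epsilon\wt\phi(s)=0$. Here $s$ is a coordinate along $C$, and on $E$ we have $\wt\phi=\phi|_C$ and $A=\{x'=0\}$. Let $\pi\colon B_1\to\wt B$ be the space of zeros $s_1$ of $\wt\phi$. It is smooth, and $\pi$ is flat and quasi-finite. The locus $Y=\{s_1=0\}$ maps isomorphically to a divisor in $\wt B$, which meets each $\P^{g-1}$ in a hyperplane. The function $\epsilon\wt\phi(0)$ shows that
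\begin{equation}\label{principal}
E+Y\ \text{ is a principal divisor on }\wt B.
\end{equation}

Over $B_1$, blow up the local Weil divisor $\{x=s-s_1=0\}$ in the family of surfaces. This changes a fibre only when it is singular at the marked point, and it replaces $S\cup A$ by $S\cup\operatorname{Bl}_{s_1}A$. Let $\La_1\supset\pi^*\La'$ be the sheaf of lattices of the new family. The bundle $V'$ is unchanged. Along $Y$, the sum of $u$ and the exceptional curve lifts to a section $\xi$ of $\La_1$ with
$$
\xi^2=-1,\qquad\xi\cdot\La^\perp=0,\qquad k\,\xi\cdot L\equiv-1\pmod{k+a}.
$$

\begin{cor}\label{off}
$\cZ'$ is modular on $B^\circ$.
\end{cor}

\begin{proof}
Let $\Sigma'$ be a Severi stratum meeting $B^\circ$. Since $g$ is quadratic in $a$, Proposition \ref{drop}(a) shows that its closure in $\wt B$ meets the $\P^{g-1}$ over $(S,A)$ in positive dimension. So the closure meets $Y$. By (b), nearby members of $\Sigma'$ carry the class $\xi$, whose degree is prime to the odd number $k+a$. Hence all members carry such a class. By (c) the induction hypothesis applies to them, and we conclude by Corollary \ref{glue}.
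\end{proof}

\subsection{Limits of sheaves}\label{limits}
Blow up $X\times\wt B$ along $\{f=\epsilon=0\}$. Over $E$ the 3-fold becomes $X\cup_A\P_A$, where $\P_A$ is the projective completion of the normal bundle of $A$. The surface becomes $S\cup_CT$, where
$$
T=\{z\sigma+\phi=0\}\subset\P_A,\qquad f=\epsilon z.
$$
The surface $T$ is integral. Following \cite{LW} we allow chains of copies of $\P_A$ to be inserted along $A$, and so chains of ruled surfaces along $C$.

Let $\wt M\to\wt B$ parameterize the twisted sheaves on these surfaces of the following kind. They are glued from rank 1 torsion-free sheaves on the components, along torsion-free restrictions to the copies of $C$. On each inserted surface they have degree 0 on the rulings and are not pulled back from $C$. We identify sheaves which differ by an automorphism of the chain, or by a twist by $\O(\P_A)$, whose class is $\pm\rho$ up to a twist by $L$-degree zero classes supported on $T$. Over $B^\circ$ we get $M'$.

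\begin{lemma}\label{proper}
The part $\{\chi(F)\ge m\}$ of $\wt M$ is separated and proper over $V'\oplus\R$.
\end{lemma}

\begin{proof}
On an inserted surface, the derived direct image of $F(-C)$ on $C$ is a torsion sheaf in degree 1, which vanishes only if $F$ is a pullback. So each inserted surface lowers $\chi$. Twisting by $\O(\P_A)$ puts the degree on $C$ in a fixed interval. Lemma \ref{bounded}, applied over $B$ and to the components over $E$, now gives boundedness. As before it remains to consider a meromorphic family over a punctured disc.

Suppose that its general fibre is not degenerate. At the generic point of $C$ the total space has the form $zw=t^m$, and its class group is generated by a component of the central fibre. So there is a reflexive extension $\mathcal F$ which is invertible there. Near any point of $C$ choose an embedding $\mathcal F\subset\O$ which is an isomorphism generically along $C$. Its cokernel is finite over the surface $\{zw=t^m\}$. Make the toric blow up of that surface given by the Newton polygon of the first nonzero Fitting ideal of the cokernel, and refine it so that strict transforms of associated curves miss the fixed points. The strict transform of the cokernel is then free at the fixed points.

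Finitely many such neighbourhoods cover $C$. After a base change, a common refinement of the blow ups inserts a chain. The reflexive pullback of $\mathcal F$ is flat over the nodes, with torsion-free restrictions to the copies of $C$, and it has degree 0 on the rulings. Contracting the ruled surfaces on which it is a pullback gives a limit. Two limits become reflexive on a common chain, and agree in codimension 1 up to twists by $\O(\P_A)$ and the central fibre. So they are equal in $\wt M$.

If the general fibre is degenerate, we apply the same procedure to each component. The limits glue because the compactified Jacobian of an integral curve is separated.
\end{proof}

Cut a degenerate 3-fold along one of the copies of $A$, and call the side containing $T$ the \emph{cap}. Let $F_0$ and $G$ be the restrictions of $F$ to the other side and to the cap. There is an exact triangle
\begin{equation}\label{triangle}
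R\Hom(G,G(-A))\to R\Hom(F,F)\to R\Hom(F_0,F_0).
\end{equation}
The first term lies in degrees 1 and 2. To see this, note that on each component the sheaf is simple, so has no nonzero endomorphism vanishing on the copy of $A$ nearer to $X$. Working towards $T$, this kills $\Hom$. The Serre dual of $\Ext^3$ consists of endomorphisms twisted by the dualizing sheaf of the whole 3-fold. On the last component these are endomorphisms of the kind just described. The same holds on each other component once we know that they vanish at its far end. So they vanish too.

The same argument shows that $\Hom$ and $\Ext^3$ of the other two terms are $\CC$. Therefore $\wt M$ has a virtual class of dimension $N'$ extending that of $M'$. By \eqref{triangle} and \cite{LW,MPT}, its intersection with $E$ is the sum, over all splittings of the charges, of the virtual classes of
\begin{equation}\label{split}
M^{\mathrm{rel}}\times_JM^{\mathrm{cap}}.
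\end{equation}
Here $M^{\mathrm{rel}}$ parameterizes the $F_0$, and $J$ is the relative compactified Jacobian of $C$. The map $M^{\mathrm{cap}}\to J$ is proper with a perfect relative obstruction theory. Its relative virtual dimension is $-N_A-1$, because the first term of \eqref{triangle} has rank 0, and $\phi$ is confined to $\Phi\subset H^0(L^{k+a}|_A)$ and taken up to scale.

\subsection{The residue}
By Lemma \ref{proper}, $\cZ'$ has a closure $\overline\cZ{}'$ over $\wt B$, which is a periodic cycle for $\La'$. Its charges along $E$ are those of sheaves, so they are invariant under $H^1(C)$.

The normalization of $C$ has positive genus. So we can fix $\Gamma\cong\Z^2$ in $H^1(C,\Z)$, constant on $U$, with nonzero cup product. Intersect $\overline\cZ{}'$ with $E$, push forward along $\P^{g-1}$, and sweep along $\Gamma$. We get a periodic cycle $\cY$ over $U$ for the lattice $\La^\perp$, of codimension $2\dim U+1$.

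\begin{prop}\label{resmod}
$\cY$ is modular.
\end{prop}

\begin{proof}
The components of $\cZ'$ lie generically over Severi strata. By Proposition \ref{drop}(b), $\pi$ is \'etale and $\La_1=\pi^*\La'$ over these strata. So $\pi^*\overline\cZ{}'$ refines to a periodic cycle for $\La_1$. Let $\mathsf F(\cN)$ be the homotopy fibre product of the complexes computing
$$
\sH^*(\wt B,\La';\cN)\longrightarrow\sH^*(B_1,\pi^*\La';\cN)\longleftarrow\sH^*(B_1,\La_1;\cN).
$$
The classes of our two cycles lift to some $c\in H^{2N'+1}\mathsf F(\K)$.

Over $B^\circ$, Lemma \ref{support}(a) shows that $c$ is determined by these two classes. Both are modular there, by Corollary \ref{off} and Lemma \ref{support}(b). So $P^sc$ vanishes over $B^\circ$ with coefficients in $\K/\omega^w$. Adding a boundary to a manifold does not change the direct image of a constant sheaf. Hence the same vanishing holds on the real oriented blow up of $E$, and so on its boundary $U\times S^{2g-1}$.

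Along $Y\cap E$ the map $\La^\perp\to\La_1$ factors through $\La^\perp\oplus\Z\xi$. The map $D(0)\to D(\Z\xi)$ is dual to evaluation at the origin of the section of $\O([0])$, so it is zero. This is \eqref{odd}. Thus restriction from $\La_1$ to $\La^\perp$ has a null-homotopy along $Y\cap E$ which is defined over $\mathcal M$. It gives a map, natural in $\cN$,
$$
H^*\mathsf F(\cN)\longrightarrow\sH^*\big((E,Y\cap E),\La^\perp;\cN\big)
$$
lifting restriction to $E$. So we can integrate $c$ over the pair $(\P^{g-1},\P^{g-2})$ instead of $\P^{g-1}$. The hemisphere $\{\phi(p)\ge0\}$ in $S^{2g-1}$ maps to this pair with degree 1. The integral can therefore be computed on $U\times S^{2g-1}$, where $c$ is modular. Finally, sweeping preserves modularity.
\end{proof}

We now identify $\cY$. Let $\cP=\cZ\times\Theta_{\La_A}$, a periodic cycle over $U$ for $\La\oplus\La_A$. Its terms are indexed by a sheaf $F$ on $S$ and a twisted line bundle $\gamma$ on $A$. Put
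$$
j=\chi\big(F(A)|_C\big)-\chi(\gamma|_C).
$$
We regard $\cP$ as a cycle in $W\oplus\R$, where $W=V\oplus V_A\oplus\R$ records the twists and the total degree, and the last coordinate is $j$. Let $\cP_j$ be the part with given $j$ and with $\chi(u)=\chi(0)$. It is a periodic cycle in $W$ for $\Pi^\perp$, and translation by $u$ takes $\cP_j$ to $\cP_{j+1}$.

\begin{prop}\label{value}
Up to a nonzero rational factor, $[\cY]$ is the pullback of $P^{-e(A)}[\cP_0]$ along $\La^\perp\to\Pi^\perp$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a number.}
A point $(F_0,G)$ of \eqref{split} has charges of the kind just described. We take $F=F_0(-A)$, and let $\gamma$ be the determinant of the direct image of $G$ on $A$. Twisting by $\O(\P_A)$ changes these charges by $\rho$, so we can normalize them by $\chi(u)=\chi(0)$. The weight of the glued sheaf is that of $(F,\gamma)$ times $(-1)^jq^{\chi(\gamma)-\chi(G)}$, up to an overall sign. Here we use that $k$ is odd and $a$ is even.

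The integer $j$ can be read from the charges on $\La'$, so it extends to $\wt M$ near $E$. Twisting $G$ by $\O(A)$ shifts $j$ by $2g-2$, and shows that $\chi(\gamma)-\chi(G)$ grows quadratically in $j$. So all the sums over $j$ below converge.

Extend the image of $\xi$ to a section of $V'\oplus\R$ near $E$ which along $E$ is pulled back from $U$. Translate the $j$th part of everything by $-j$ times this section. This does not change $[\cY]$. By Lemma \ref{severi}(c), each coefficient of $\cY$ is now supported on the preimage of an analytic set $\Xi\subset W$ whose codimension is at least that of $\cY$. So $\cY$ is the pullback of a cycle, and it is enough to find its multiplicities.

Take a small disc transverse to $\Xi$ at a general point and lift it generically to $V'\oplus\R$. Multiply it by $\P^{g-1}$ and by the torus $\Gamma_\R/\Gamma$. Extend the product to a submanifold $\mathsf C$ of $(V'\oplus\R)/\Gamma$ over a neighbourhood of $E$. The multiplicity is $\overline\cZ{}'\cdot E\cdot\mathsf C$.

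We may take the origin of the coordinate $s$ to be very general. Then $E\cap Y$ cuts the closure of the image of $M'$ in codimension 2, and $\mathsf C$ misses this intersection. Since $\overline\cZ{}'$ and the virtual class of $\wt M$ agree away from $E$, they have the same intersection with the principal divisor \eqref{principal}. Hence
\begin{equation}\label{two}
\overline\cZ{}'\cdot E\cdot\mathsf C=[\wt M]^{vir}\cdot E\cdot\mathsf C+[\wt M]^{vir}\cdot Y\cdot\mathsf C,
\end{equation}
where all terms carry their weights.

\medskip\noindent\emph{Step 2: the last term of \eqref{two} vanishes.}
Fix the charge $\chi$ on $\La^\perp$. We must find the signed virtual degree of a compact space $R$ of virtual dimension 0. Along $Y$ the surfaces have a marked point $p'$ with local equation $zx+\wt\phi(s)=0$. Over $E$ it lies in $T\setminus C$. It is an $A_{l-1}$ point, where $l\ge1$ is the order of $\wt\phi$ at 0. Away from $p'$ the class $\xi$ is that of a twisted line bundle, which generates the local class group $\Z/l$.

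Where $l=1$ it is a line bundle everywhere. As $\xi^2=-1$, there is a unique $m\ne0$ with $\chi(F\otimes\xi^m)=\chi(F)$, and $m$ is odd. Tensoring by $\xi^m$ preserves $\chi|_{\La^\perp}$, and preserves $\mathsf C$ because of our translation. So it is an involution of $R\cap\{l=1\}$, with its Kuranishi structure, which reverses the sign $(-1)^j$. It is therefore enough to remove the locus $\{l\ge2\}$ by a perturbation which commutes with the involution.

Since the twist is allowed to vary and $H^1(\O_{S'})=0$, deformations of $F$ over a given deformation of the surface are local. They are governed by a complex supported where $F$ is not invertible. So near a point with $l\ge2$ the moduli space is the fibre product over $Y$ of an inner factor, supported at $p'$, and an outer factor. The outer factor is the Kuranishi space of the sheaf $F^{\mathrm{out}}$ which is invertible at $p'$ and agrees elsewhere with a twist of $F$ by a power of $\xi$. This factor, and the translated point of $V'\oplus\R$, depend only on the restriction of $F$ to the complement of $p'$, up to such twists. Perturbations pulled back from the outer factor therefore commute with the involution.

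Stratify $R\cap\{l\ge2\}$ by $l$ and by the charges of $F^{\mathrm{out}}$ modulo $l\xi$. There are finitely many strata. Each maps to a moduli space of sheaves $F^{\mathrm{out}}$ over a locus of codimension $l-1$ in $Y$. After cutting by $\mathsf C$ that space has virtual dimension $1-l<0$. So a general small multivalued perturbation of the outer factor has no zeros near any given compact part of the stratum.

We choose these perturbations inductively, starting with closed strata. Near the boundary of a stratum, the perturbation already chosen is pulled back from the outer factor of a deeper stratum. That is a factor of the present outer factor. So the perturbation has the required form there, and we extend it. At the end no zeros remain near $\{l\ge2\}$, and the rest cancel in pairs.

\medskip\noindent\emph{Step 3: the first term of \eqref{two}.}
We use \eqref{split}. Fix $\gamma$, $j$ and $\chi(G)$. The relative virtual class of $M^{\mathrm{cap}}$ pushes forward to a cohomology class of degree $2N_A+2$ on $J\times_UV'/\Gamma$. It is supported where the twist on $A$ equals $\gamma^{0,2}$. Integrating over $V_A$ and $\Gamma_\R/\Gamma$ leaves a class of degree 0. The compactified Jacobian of an integral locally planar curve is irreducible \cite{AIK}, so this class is a constant, the same over all of $U$. Tensoring shows that it depends only on $j$ and $\chi(\gamma)-\chi(G)$. Let $\kappa_j\in\K$ be the generating series of these constants.

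Now apply the same argument to $S$ itself under the degeneration of $X$ to $X\cup\P_A$. The cap is then a ruled surface over $C$. We find that $\cZ$ is the cycle of $M^{\mathrm{rel}}$ multiplied by a series $\kappa=1+O(q)$, whose leading term comes from the sheaves pulled back from $C$. Therefore $\cY$ is the pullback of $w\cP_0$, where
$$
w=\pm\,\kappa^{-1}\sum_j(-1)^j\kappa_j\in\K
$$
does not depend on the component of $\Xi$.

\medskip\noindent\emph{Step 4: the value of $w$.}
We may compute $w$ at a point of $U$ where $S$ and $C$ are smooth. Nearby integral surfaces have only $A_n$ singularities, so $\cZ'$ is the closure of \eqref{smooth}. Pass to the cover which orders the zeros $p_1,\dots,p_{2g-2}$ of $\phi$ on $C$. There the family has a small modification with special fibres $S\cup\operatorname{Bl}_{p_1,\dots,p_{2g-2}}A$.

The graphs whose closures meet $E$ are those of classes on this surface. Such a class is given by a class on $S$ and a class $\gamma+\sum n_iE_i$ on the blow up, with $\sum n_i=j$. The exceptional curves $E_i$ lower its Euler characteristic by $\sum n_i(n_i-1)/2$. Its component in $\operatorname{Jac}C$ is $\sum n_ip_i$, up to a constant. Since $e(S')=e(S)+e(A)+3(2g-2)$, we obtain, up to a nonzero constant,
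$$
w=P^{-e(A)-3(2g-2)}\sum_{n\in\Z^{2g-2}}\delta(n)\prod_i(-1)^{n_i}q^{n_i(n_i-1)/2}.
$$
Here $\delta(n)$ is the intersection number of $\Gamma_\R/\Gamma$ with the image of the variety of ordered canonical divisors under $\sum n_ip_i$.

Now $\delta(n)$ is the integral of the pullback of a constant $(2g-2)$-form on $\operatorname{Jac}C$. So it is a homogeneous polynomial of degree $2g-2$ in $n$. By \eqref{odd} only the monomial $\prod n_i$ contributes. Jacobi's identity
$$
\sum_n(-1)^nn\,q^{n(n-1)/2}=-P^3
$$
shows that the sum is a constant times $P^{3(2g-2)}$.

The constant comes from $n\in\{0,1\}^{2g-2}$. For these $n$ the image has dimension $\le\min(j,2g-2-j)$, so only $j=g-1$ contributes. In that case the image is a positive multiple of the theta divisor. This meets $\Gamma_\R/\Gamma$ nontrivially, by our choice of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Propositions \ref{resmod} and \ref{value} and Lemma \ref{support}(c), $\cP_0$ is modular.

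Consider the functional on $O(\Pi)$ taking $y^\chi$ to $q^{-\chi(0)}$ if $\chi(u)=\chi(0)$, and to zero otherwise. It is invariant under $u$, so with the generator of $H_1(\Z u,\Z)$ it defines an element of $D(\Pi)\otimes\K$. Contraction with this element keeps the terms with $\chi(u)=\chi(0)$ and sweeps them along $u$. It takes $[\Theta_\Pi]$ to $\pm1$ and $[\cP]$ to $\pm[\cP_0]$. Since $D(\Pi)$ has rank 1,
$$
[\cZ]\otimes[\Theta_{\La_A}]=[\cP]=\pm[\cP_0]\otimes[\Theta_\Pi].
$$
By Lemma \ref{theta} both theta classes are modular and invertible. Hence $\cZ$ is modular near $S$, which completes the induction.
\end{proof}

\section{Proof of Theorem \ref{main}}
For $k=1$ the hypothesis on $\lambda$ in Theorem \ref{local} is empty. So by Corollary \ref{glue}, $\cZ$ is modular on all of $|L|$. Restrict it to the constant lattice $\La_X$ and integrate over $|L|$. This intersects $\cZ$ with the zero section of $V$, and so computes the virtual degrees of the spaces of untwisted sheaves.

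For $\mu\in\La_X^*/\La_X$ let $\Theta_\mu$ be the class of
$$
\sum_{x\in\mu+\La_X}(-1)^{x\cdot L}\,[x\cdot L]\;y^{\chi_x},\qquad\chi_x(\lambda)=\tfrac12\big(x+\lambda-\tfrac12L\big)^2,
$$
where we now allow fractional powers of $q$. Let $S\in|L|$ be smooth, with lattice $\La_S$. Since $\chi(\O_S)=(L^3-\sig\La_S)/8$, equation \eqref{smooth} and Lemma \ref{theta} show that
\begin{equation}\label{first}
\eta^{\,e(S)+3\sig\La_S}\sum_\mu h_\mu\Theta_\mu
\end{equation}
is the $q$-expansion of a section of $R^1\pi_*\cL_{\La_X}\otimes\omega^{2b^+(S)-b^-(S)}$ over $\mathcal M$.

It remains to see how the $\Theta_\mu$ transform. Let $\La_v$ be the orthogonal complement of $\La_X$ in $\La_S$. It is even, with $b^+=2N$. By \cite{Ni} there is an even negative definite lattice $\La_0$ with the same discriminant form, and $\sig\La_0\equiv\sig\La_v\pmod8$. Gluing it to $\La_X$ gives a unimodular lattice $\La_2$ with characteristic vector $L$. Lemma \ref{theta} for $\La_2$, pulled back to $\La_X\oplus\La_0$, says that
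\begin{equation}\label{second}
\eta^{3\sig\La_2}\sum_\mu\Theta_\mu\otimes\theta_\mu
\end{equation}
is a section of $R^1\pi_*\cL_{\La_X}\otimes\pi_*\cL_{\La_0}\otimes\omega^{2-b^-(\La_2)}$. Here the $\theta_\mu(\tau,z)$ are the classical theta functions of $\La_0(-1)$.

The section \eqref{second} vanishes nowhere, since pullback by an isogeny is injective on cohomology. It is invariant under the theta group, which acts irreducibly on both factors. So it identifies $R^1\pi_*\cL_{\La_X}$ with the dual of $\pi_*\cL_{\La_0}$, up to a power of $\omega$. Under this identification, \eqref{first} becomes the functional
$$
\theta_\mu\longmapsto\eta^{\,e(S)+3(\sig\La_v-\sig\La_0)}h_\mu.
$$
It is defined over $\mathcal M$, and the $\theta_\mu$ are a holomorphic frame over the upper half plane. Hence the $h_\mu$ converge. The factor $\eta^{3(\sig\La_v-\sig\La_0)}$ is a power of the discriminant. Comparing weights, we find that the vector $\eta^{e(S)}h_\mu$ has weight $\frac12\rk\La_v$ and the same multiplier as the $\theta_\mu$.

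Under $\tau\mapsto-1/\tau$ the $\theta_\mu$ transform by the finite Fourier transform times $(-i\tau)^{\rk\La_0/2}$. We have $\rk\La_v-\rk\La_0\equiv4N\pmod8$, so
$$
(-i\tau)^{\rk\La_0/2}\,\tau^{(\rk\La_v-\rk\La_0)/2}=(-1)^N(-i\tau)^{\rk\La_v/2}.
$$
Applying the transformation twice gives $h_\mu=h_{-\mu}$, so the sign in the Fourier kernel is immaterial. Finally $\eta(-1/\tau)=(-i\tau)^{1/2}\eta(\tau)$ and $\rk\La_v-e(S)=-2-b_2(X)$. This proves Theorem \ref{main}.\qed

\section{MNOP invariants and reducible classes}
The hope expressed in \cite{GST} was that modularity would let finitely many curve counts determine infinitely many invariants. Theorem \ref{main} gives the following statement of this kind.

\begin{cor}
Assume \eqref{hyp}. Then all the invariants $DT(\mu,m)$ are determined by the classical invariants of $(X,L)$ and finitely many MNOP invariants of $X$.
\end{cor}

\begin{proof}
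A weakly holomorphic form of negative weight with unitary multiplier is determined by its finitely many polar coefficients. Feyzbakhsh and Thomas \cite{FT2} express each Donaldson-Thomas invariant by a universal formula in finitely many rank 1 invariants. The Bogomolov-Gieseker inequality which they need is now known on every Calabi-Yau 3-fold \cite{LLPZ,Re}.
\end{proof}

The polar coefficients cannot be chosen freely: they pair to zero with every cusp form of the dual multiplier and weight $3+b_2(X)/2$. So Theorem \ref{main} also gives relations among MNOP invariants. Two such relations were found numerically in \cite[Section 3]{AFKPS2}.

We used integrality in two places. It makes the twisted moduli spaces proper without a stability condition, and it makes the compactified Jacobian of $C$ separated and connected, so that the cap contributes a scalar. For reducible classes both depend on a choice of stability, and the change with that choice should produce the anomaly of \cite{AP}. Non-reduced surfaces also carry sheaves of higher rank, which we do not expect a single added surface to smooth. Our argument proves nothing in these cases.

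\end{document}
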